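# Hurwitz numbers in every genus: positive formulas and uniform asymptotics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We express the connected double Hurwitz numbers of all genera through one positive sum over bipartite graphs satisfying Hall's condition. For single Hurwitz numbers the generating function is a weighted volume of a permutohedron, and also an exponential moment of the maximum of an explicit random function on the circle. We deduce an asymptotic equivalent for single Hurwitz numbers as the genus tends to infinity, uniformly over all degrees and all ramification profiles. In particular this answers a question of Chapuy, Louf and Walsh.

## 1. Introduction

Let $\sigma\in S_d$, $d\ge2$, have cycle lengths $\alpha=(\alpha_1,\dots,\alpha_m)$, and put $r=d+m+2g-2$. Let $c_g(\alpha)$ be the number of ways to write $\sigma$ as a product of $r$ transpositions that generate $S_d$. Up to normalization, this is the single Hurwitz number of genus $g$.

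### Previous results

**Exact formulas.** Closed formulas are due to Hurwitz for $g=0$, to Vakil [V] and Goulden–Jackson [GJ] for $g=1$, and to Shapiro–Shapiro–Vainshtein [SSV] for $m=1$. Vakil interpreted the numbers for $g\le1$ as counts of graphs and asked for such an interpretation in every genus.

In general one has the ELSV formula [ELSV] in terms of Hodge integrals, and operator formulas [O, J, BDKS]. Duchi, Poulalhon and Schaeffer [DPS] found a positive tree formula for double Hurwitz numbers in genus $0$.

**Asymptotics.** For $\alpha=1^d$, equivalents are known when one of $g,d$ is fixed; see [DYZ]. For other profiles in fixed degree, see [ALR] and its references. When both $g$ and $d$ grow, the best results I know are these.

- Louf and Teyssier [LT] give an equivalent, even for double Hurwitz numbers, when $2g/d-\log d\to\infty$.
- For $g$ proportional to $d$, Chapuy, Louf and Walsh [CLW] estimate the *disconnected* numbers for $\alpha=1^d$ up to a factor $e^{o(d)}$. They pose the connected case as an open problem, even to this precision.

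For comparison, Budzinski and Louf [BL] count triangulations of linear genus up to a subexponential factor. Full bivariate equivalents are known for some one-part models [EFLW, BaL].

### New results

Let $\mu=(\mu_1,\dots,\mu_m)$ and $\nu=(\nu_1,\dots,\nu_n)$ be compositions of $d$. Let $H_g(\mu,\nu)$ be the automorphism-weighted number of connected genus $g$ covers of $\mathbb P^1$ with labelled profiles $\mu,\nu$ over $0,\infty$ and with $2g-2+m+n$ other fixed simple branch points. Put
$$\mathcal H(\mu,\nu)=\prod_i\mu_i\prod_j\nu_j\;\sum_{g\ge0}H_g(\mu,\nu)\frac{h^{2g-2+m+n}}{(2g-2+m+n)!},\qquad C_\alpha(h)=\sum_{g\ge0} c_g(\alpha)\frac{h^r}{r!}.$$
Then $\mathcal H(\alpha,1^d)=d!\,C_\alpha(h)$. Write $q=e^h$ and $\mu(I)=\sum_{i\in I}\mu_i$.

For a bipartite graph $G\subseteq[m]\times[n]$ and $J\subseteq[n]$, let $N(J)\subseteq[m]$ be the set of neighbours of $J$. Call $G$ *admissible* if $\mu(N(J))\ge\nu(J)$ for every nonempty $J$, with strict inequality when $n\notin J$.

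**Theorem A (graph formula).**
$$\mathcal H(\mu,\nu)=\frac{q^{-\binom d2}}{q^d-1}\sum_{G\text{ admissible}}\ \prod_{(i,j)\in G}(q^{\mu_i\nu_j}-1).$$

These graphs differ from Vakil's: a single finite family serves all genera. Section 2.3 regroups the sum as a positive sum over trees.

For $\beta>0$ put
$$S=\frac{\sinh(\beta/2)}{\beta/2},\qquad a=\frac{\beta}{e^\beta-1},\qquad b=ae^\beta=a+\beta .$$
Define $1$-periodic functions $u$ and $\Psi$ by
$$u(x)=ae^{\beta x},\qquad \Psi(x)=\beta(x-\tfrac12)+1-u(x)\qquad(0\le x<1).$$
Normalize the Hurwitz numbers by
$$c_g(\alpha)=r!\,d^{\,m+2g-3}\prod_i\frac{\alpha_i^{\alpha_i}}{(\alpha_i-1)!}\cdot M_g,\qquad M(\beta)=\sum_{g\ge0}M_g\beta^{2g}.$$

**Theorem B (closed formulas).**

(i) Let $w$ have the Dirichlet law with parameters $\alpha$. Let $Q$ be the polytope in the simplex defined by $w(A)\ge (e^{\beta\alpha(A)/d}-1)/(e^\beta-1)$ for all $A\subseteq[m]$. Then
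$$C_\alpha(\beta/d)=\frac{(2\sinh(\beta/2))^{d-1}}{d!}\;\mathbb P(w\in Q).$$

(ii) Let $x_1,\dots,x_m$ be independent and uniform on $\mathbb R/\mathbb Z$. Then
$$M(\beta)=\frac1{S}\;\mathbb E\exp\Big(\max_{s}\sum_i\alpha_i\Psi(x_i+s)\Big).$$

Letting $\beta\to0$ in (ii) gives Hurwitz's formula $M_0=1$. Taking $m=1$ gives $M=S^{d-1}$, the formula of [SSV].

For the asymptotic theorem, define
$$P_k=\int_{ka}^{kb}\frac{t^{k-1}e^{-t}}{(k-1)!}\,dt,\qquad \theta_k=\frac{\beta\,(ka)^ke^{-ka}}{(k-1)!\,P_k},$$
$$V=\sum_i\alpha_i(1-\theta_{\alpha_i}),\qquad \rho(\beta)=(d-1)\frac\beta2\coth\frac\beta2+\sum_i\theta_{\alpha_i}.$$

**Theorem C (uniform asymptotics).** For $g$ larger than an absolute constant, the equation $\rho(\beta)=r+1$ has a unique solution $\beta>0$. At this solution,
$$c_g(\alpha)=(1+o(1))\;\frac{r!}{d!}\Big(\frac d\beta\Big)^{r}\Big(2\sinh\frac\beta2\Big)^{d-1}\sqrt{\frac{2V}{\pi d\,\beta\rho'(\beta)}}\;\prod_{i=1}^mP_{\alpha_i}.$$
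The error tends to $0$ as $g\to\infty$, uniformly over all $d\ge2$ and all $\alpha$.

For $\alpha=1^d$ and $\beta=2y$ we have $P_1=2e^{-y\coth y}\sinh y$ and $\theta_1=y^2/\sinh^2y$, so the formula is elementary. For $d=3$, $g=1$ it gives about $246$; the true value is $240$.

If $g/d\to\xi\in(0,\infty)$, it yields
$$c_g(1^d)=\frac{r!\,d^r}{d!}\left(\frac{4\sinh^2y\;e^{-y\coth y}}{(2y)^{2+2\xi}}\right)^{d}e^{o(d)},\qquad y\coth y+\frac{y^2}{\sinh^2y}=2+2\xi .$$
This is the estimate asked for in [CLW].

The remaining regime is bounded genus. Let $\omega$ be $1$-periodic with $\omega(x)=\frac1{24}-\frac12(x-\frac12)^2$ on $[0,1]$. Put $W_\alpha=\max_s\sum_i\alpha_i\omega(x_i+s)$.

**Theorem D.** For fixed $g$, we have $M_g\sim\mathbb E[W_\alpha^g]/g!$ as $d\to\infty$, uniformly in $\alpha$. Moreover, for $2g-2+m>0$,
$$\int_{\overline{\mathcal M}_{g,m}}\frac1{\prod_i(1-\alpha_i\psi_i)}=d^{\,2g+m-3}\,\frac{\mathbb E[W_\alpha^g]}{g!}.$$

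Together, Theorems C and D give an equivalent for $c_g(\alpha)$ in every regime with $g+d\to\infty$.

### Sources of the methods

We start from the Schur function formula in [O]. The cancellation in Lemma 2 is of the kind found in Weisner's theorem and in Reineke's solution of the Harder–Narasimhan recursion. The permutohedron was suggested by Buryak's formula [B] for the Witten–Kontsevich $n$-point function. Section 5 combines the Siegmund–Yakir change of measure for maxima with the likelihood-ratio method of Ibragimov and Has'minskii. Section 6 is a Hayman-type local limit argument.

## 2. The graph formula

Assume $h>0$; the identities extend to other $h$ by analyticity.

Let $\nu'$ be $\nu$ with its last part lowered by $1$. Let $\tilde\nu$ be $\nu$ with its last part lowered by $\frac12$, and put $\tilde\mu_i=\mu_i-\frac1{2m}$. Then $\tilde\mu$ and $\tilde\nu$ have equal sums. For $\emptyset\ne I\subsetneq[m]$ and any $J\subseteq[n]$, integrality gives
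$$\tilde\mu(I)\ne\tilde\nu(J),\qquad\text{and}\qquad \tilde\mu(I)<\tilde\nu(J)\iff\mu(I)\le\nu'(J).\tag{1}$$
A *chain* is a sequence $\emptyset=A_0\subsetneq A_1\subsetneq\dots\subsetneq A_k=[m]$.

### 2.1. An alternating sum

**Lemma 1.** With $K_t=\mu(A_t)$,
$$\mathcal H(\mu,\nu)=\frac{q^{-\binom d2}}{q^d-1}\sum_{\text{chains}}(-1)^{k-1}\sum_\phi\prod_{j=1}^n\big(q^{\nu_jK_{\phi(j)}}-q^{\nu_jK_{\phi(j)-1}}\big).\tag{2}$$
The inner sum is over maps $\phi:[n]\to[k]$ with $\nu'(\{j:\phi(j)\le t\})\ge K_t$ for $0<t<k$.

*Proof.* Let $\tau=\sum_\lambda q^{\operatorname{cont}(\lambda)}s_\lambda(p)s_\lambda(p')$, where $\operatorname{cont}$ is the sum of the contents and $p,p'$ are power sums. The Frobenius formula, in the form given in [O], says that
$$\mathcal H(\mu,\nu)=\prod_i\mu_i\frac{\partial}{\partial p_{\mu_i}}\prod_j\nu_j\frac{\partial}{\partial p'_{\nu_j}}\,\log\tau\,\Big|_{p=p'=0}.$$

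Fix $n_0>d$ and take a space with basis $e_x$, for integers $x>-n_0$. Define $Be_x=q^xe_{x+1}$ and $\Lambda e_x=e_{x-1}$, with $e_{-n_0}=0$. Let $\Pi$ be the projection onto the span of the $e_x$ with $x\le0$. Put
$$\Gamma_+=\exp\sum_l p_lB^l/l,\qquad \Gamma_-=\exp\sum_l p'_l\Lambda^l/l.$$

By Jacobi–Trudi, the minor of $\Gamma_+$ with rows $\lambda_i-i+1$ and columns $1-i$, for $1\le i\le n_0$, is $q^{\operatorname{cont}(\lambda)}s_\lambda(p)$. The minor of $\Gamma_-$ with these rows and columns interchanged is $s_\lambda(p')$. By Cauchy–Binet, $\tau$ agrees up to degree $d$ with the determinant of $\Pi\Gamma_-\Gamma_+\Pi$ on the range of $\Pi$.

The operator $\Gamma_-^{-1}$ preserves that range and is unitriangular on it. So we may replace $\Gamma_-\Gamma_+$ by $\Gamma_-\Gamma_+\Gamma_-^{-1}$. Put $E_l=\Gamma_-B^l\Gamma_-^{-1}$. Expanding $\log\det=\operatorname{tr}\log$ and applying the $p$-derivatives gives
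$$\sum_{k\ge1}\frac{(-1)^{k-1}}k\sum_{(I_1,\dots,I_k)}\operatorname{tr}\big(\Pi E_{\mu(I_k)}\cdots\Pi E_{\mu(I_1)}\big),$$
where $(I_t)$ runs over ordered partitions of $[m]$ into nonempty blocks.

After the $p'$-derivatives, every word contains $d$ letters $B$ and $d$ letters $\Lambda$. Diagonal entries within distance $d$ of the cutoff contribute $O(q^{-dn_0})$, and the others are unaffected by it. So we may let $n_0\to\infty$ and allow all $x\in\mathbb Z$. Then $\Lambda B=qB\Lambda$, and
$$E_l=B^l\exp\sum_jp'_j(q^{jl}-1)\Lambda^j/j.$$
Hence
$$\mathcal H=\sum_k\frac{(-1)^{k-1}}k\sum_{(I_t,J_t)}\prod_t\prod_{j\in J_t}(q^{\mu(I_t)\nu_j}-1)\;\operatorname{tr}\big(\Pi B^{\mu(I_k)}\Lambda^{\nu(J_k)}\cdots\Pi B^{\mu(I_1)}\Lambda^{\nu(J_1)}\big),$$
where $(J_t)$ is an ordered partition of $[n]$ into $k$ possibly empty blocks.

The summand is invariant under cyclic rotation of the pairs $(I_t,J_t)$. By (1), the $k$ partial sums of $\tilde\mu(I_t)-\tilde\nu(J_t)$ are distinct. Thus exactly one rotation makes all proper partial sums negative. Keep that rotation and drop the factor $1/k$.

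Set $A_t=I_1\cup\dots\cup I_t$ and $\phi(j)=t$ for $j\in J_t$. By (1), the condition on the rotation is the stated condition on $\phi$.

For this rotation the unperturbed partial sums are at most $0$, so the projections retain exactly the starting vectors $e_x$ with $x\le0$. Moving every $\Lambda$ to the right shows that the trace is
$$q^{\sum_t\nu(J_t)K_{t-1}}\sum_{x\le0}q^{dx-d(d+1)/2}=q^{\sum_t\nu(J_t)K_{t-1}}\,\frac{q^{-\binom d2}}{q^d-1}.$$
This gives (2). ∎

### 2.2. Cancelling the signs

**Lemma 2.** Let $f$ be a function on subsets of $[m]$ with $f(\emptyset)=f([m])=0$. Suppose $f$ is submodular, that is, $f(A\cap A')+f(A\cup A')\le f(A)+f(A')$. Then
$$\sum_{\text{chains}}(-1)^{k-1}\,\mathbf 1[f(A_t)<0\text{ for }0<t<k]=\mathbf 1[f\ge0].$$

*Proof.* Call $A$ *bad* if $f(A)<0$. If no set is bad, only $k=1$ contributes. Otherwise let $A_*$ minimize $f$. If $A$ is bad, so is $A\cap A_*$, because
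$$f(A\cap A_*)\le f(A)+f(A_*)-f(A\cup A_*)\le f(A).$$

For bad $A$, let $\chi(A)$ be the sum of $(-1)^l$ over strictly increasing sequences of $l\ge1$ bad sets ending in $A$. Put $\chi(\emptyset)=1$, and $\chi=0$ on all other sets. The sum to be computed is $\sum_A\chi(A)$. For every bad $A$ we have $\sum_{A'\subseteq A}\chi(A')=0$.

We show by induction on $|A|$ that $\chi(A)=0$ if $A\not\subseteq A_*$. For such a bad $A$, the induction hypothesis gives
$$0=\chi(A)+\sum_{A'\subseteq A\cap A_*}\chi(A')=\chi(A).$$
The total is therefore $\sum_{A\subseteq A_*}\chi(A)=0$. ∎

*Proof of Theorem A.* We have
$$q^{\nu_jK_t}-q^{\nu_jK_{t-1}}=\sum_{R\subseteq A_t,\ R\not\subseteq A_{t-1}}\ \prod_{i\in R}(q^{\mu_i\nu_j}-1).$$
Insert this into (2), reading $R$ as the neighbourhood $N(j)$ in a graph $G$. We obtain a weighted sum over graphs with every $N(j)$ nonempty. The coefficient of $G$ is the alternating sum of Lemma 2 for
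$$f_G(A)=\tilde\mu(A)-\tilde\nu(\{j:N(j)\subseteq A\}).$$
This function is submodular, since each $A\mapsto\mathbf 1[N(j)\subseteq A]$ is supermodular. It vanishes at $\emptyset$ and $[m]$. Finally, $f_G\ge0$ if and only if $\tilde\mu(N(J))\ge\tilde\nu(J)$ for all $J$. By (1), this is admissibility. ∎

### 2.3. Trees and positivity

**Lemma 3.** Let $\mathbf x\in\mathbb R_{>0}^m$ and $\mathbf y\in\mathbb R_{>0}^n$ have equal sums. Suppose $\mathbf x(I)=\mathbf y(J)$ only when $I,J$ are both empty or both full. Then the graphs with $\mathbf x(N(J))\ge \mathbf y(J)$ for all $J$ form a disjoint union of intervals $\{G:T\subseteq G\subseteq T\sqcup U(T)\}$, where each $T$ is a spanning tree.

*Proof.* Consider the polytope of nonnegative matrices with margins $\mathbf x,\mathbf y$. By the supply–demand theorem, $G$ satisfies the inequalities exactly when it contains the support of a point of this polytope.

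By hypothesis every support is connected and spanning. So each vertex is supported on a spanning tree $T$, and the entries outside $T$ are free nonnegative local coordinates at that vertex. The graphs in question therefore correspond bijectively to the nonempty faces.

Assign each face to the vertex where a fixed generic linear functional is smallest on it. The faces assigned to $T$ form the stated interval, where $U(T)$ is the set of local coordinates along which the functional increases. ∎

Apply this to $(\tilde\mu,\tilde\nu)$. The sum in Theorem A becomes
$$\sum_Tq^{e(T)}\prod_{(i,j)\in T}(q^{\mu_i\nu_j}-1),\qquad e(T)=\sum_{(i,j)\in U(T)}\mu_i\nu_j.$$
Away from the resonance walls, its leading term as $h\to0$ gives the genus $0$ formula of [DPS].

Now take $\mu=\alpha$ and $\nu=1^d$. Admissibility says that $N(d)\neq\emptyset$ and that $\alpha(N(J))>|J|$ for all nonempty $J\subseteq[d-1]$. (The latter is a weighted form of Postnikov's dragon marriage condition.) The sum over $N(d)$ cancels the denominator $q^d-1$. Lemma 3 with $\mathbf x_i=\alpha_i-1/m$ and $\mathbf y=1^{d-1}$ then gives
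$$d!\,C_\alpha(h)=\sum_Tq^{e(T)-\binom d2}\prod_{(i,j)\in T}(q^{\alpha_i}-1),$$
where every $T$ has $d+m-2$ edges. By definition,
$$C_\alpha(\beta/d)=d^{-d-1}\beta^{d+m-2}\prod_i\frac{\alpha_i^{\alpha_i}}{(\alpha_i-1)!}\;M(\beta).\tag{3}$$
Since $(q^k-1)/h=\int_0^ke^{hx}dx$, the function $M$ is the Laplace transform of a compactly supported positive measure on $\mathbb R$. In particular,
$$|M(\zeta)|\le M(\operatorname{Re}\zeta)\qquad(\zeta\in\mathbb C).\tag{4}$$

## 3. Proof of Theorem B

**Part (i).** Take $\mu=\alpha$, $\nu=1^d$ and $h=\beta/d$ in (2). The value $\phi(d)$ is unconstrained, and summing over it gives $q^d-1$. Put $F(K)=(q^K-1)/(q^d-1)$.

The remaining sum over $\phi$ is $(q^d-1)^{d-1}$ times the probability of the following event: among $d-1$ independent uniform points of $[0,1]$, the $K_t$-th smallest lies below $F(K_t)$ for each $0<t<k$. These order statistics have the same joint law as $(w(A_t))_t$.

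The function $f(A)=w(A)-F(\alpha(A))$ is submodular because $F$ is convex. It vanishes at $\emptyset$ and $[m]$. Applying Lemma 2 under the expectation gives
$$d!\,C_\alpha(h)=q^{-\binom d2}(q^d-1)^{d-1}\,\mathbb P(w\in Q),$$
which is (i).

**Part (ii).** For $t\in\mathbb R^m$ put
$$w_i(t)=\frac{\alpha_ie^{\beta t_i}}{\sum_j\alpha_je^{\beta t_j}},\qquad \mathcal E(t)=\prod_i\Big(\frac{d\,w_i(t)}{\alpha_i}\Big)^{\alpha_i}.$$
Both are invariant under adding a constant to all $t_i$. Normalize $t_m=0$ and let $\Omega=\{t:w(t)\in Q\}$. The Jacobian of $t\mapsto w$ is $\beta^{m-1}\prod_iw_i$. So (i) and (3) give
$$M(\beta)=S^{d-1}\int_\Omega\mathcal E(t)\,dt_1\cdots dt_{m-1}.\tag{5}$$

We claim that $t\in\Omega$ if and only if $\mathcal E(t)\ge\mathcal E(t+k)$ for all $k\in\mathbb Z^m$. This inequality is equivalent to
$$\sum_iw_ie^{\beta k_i}\ge e^{\beta\sum_i\alpha_ik_i/d}.\tag{6}$$
For $k=\mathbf 1_A$ it is the defining inequality of $Q$ indexed by $A$.

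Conversely, let $w\in Q$. We may assume $\min k_i=0$. For $j\ge1$ put $A_j=\{i:k_i\ge j\}$ and $\delta_j=\alpha(A_j)/d\le1$. Then
$$\sum_iw_ie^{\beta k_i}=1+\sum_{j\ge1}e^{\beta(j-1)}(e^\beta-1)w(A_j)\ge1+\sum_{j\ge1}e^{\beta(\delta_1+\dots+\delta_{j-1})}(e^{\beta\delta_j}-1).$$
The right side telescopes to $e^{\beta\sum_j\delta_j}$, which proves (6). The inequality is strict if $w$ is interior to $Q$ and $k$ is not constant.

Optimizing over a common scale gives
$$\mathcal E(t)=\max_{s\in\mathbb R}\prod_i(u_ie^{1-u_i})^{\alpha_i},\qquad u_i=ae^{\beta(t_i+s)}.$$
The function $v\mapsto ve^{1-v}$ is unimodal and takes equal values at $a$ and $b=ae^\beta$. On each orbit $ve^{\beta\mathbb Z}$, it is therefore maximized by the representative in $[a,b)$. Also $aS=e^{-\beta/2}$, so
$$e^{\Psi}=S\,u\,e^{1-u}.\tag{7}$$
Thus the maximum over $k$ exists, and
$$\max_k\mathcal E(t+k)=S^{-d}\exp\Big(\max_s\sum_i\alpha_i\Psi(t_i+s)\Big).$$

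By the claim, $\Omega$ is a fundamental domain for $\mathbb Z^{m-1}$ up to a null set, and on it $\mathcal E$ equals this periodic function. Substituting into (5) proves (ii). ∎

## 4. Elementary estimates

From now on, the constants implied by $\lesssim$, $\asymp$ and $O(\cdot)$, and the constants $c>0$, are absolute. Put $D=\beta\,\partial_\beta$ and
$$\gamma=D\log S=\frac\beta2\coth\frac\beta2-1=\sum_{j\ge1}\frac{2\beta^2}{\beta^2+4\pi^2j^2}.$$
This series and the identity $D\gamma=\gamma+1-S^{-2}$ give
$$\gamma\asymp\frac{\beta^2}{1+\beta},\qquad\gamma\le D\gamma\le2\gamma,\qquad|D^2\gamma|\le4\gamma .$$

The function $\Psi$ is continuous on the circle and concave on $[0,1]$. It has mean zero, and $\Psi(0)=\Psi(1)=-\gamma$. Hence $|\Psi|\le\gamma$. Also $\Psi'=\beta(1-u)$ and $a<1<b$, so $|\Psi'|\le\beta^2$.

For $k\ge1$ put
$$z=k\gamma,\qquad f_k=\int_0^1e^{k\Psi},\qquad \ell_k=\log f_k,\qquad p_k=e^{k\Psi}/f_k.$$
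By (7),
$$f_k=\frac{(eS)^k(k-1)!}{\beta k^k}P_k,\qquad\theta_k=p_k(0)=\frac{e^{-z}}{f_k}.\tag{8}$$
Since $1\le f_k\le e^z$,
$$e^{-2z}\le\theta_k\le e^{-z},\qquad1-\theta_k\asymp\min(z,1).\tag{9}$$

Define
$$L=\sum_i\ell_{\alpha_i}-\log S,\qquad \mathfrak g=\gamma V,\qquad\kappa=\beta^2V\asymp(1+\beta)\mathfrak g .$$

**Lemma 4.** We always have $DL=\rho-(d+m-1)\lesssim\mathfrak g$ and $|D\log V|\lesssim1$. If $\mathfrak g$ exceeds an absolute constant, then $DL\asymp D^2L\asymp\mathfrak g$ and $|D^3L|\lesssim\mathfrak g$.

*Proof.* Since $ae^{-a}=be^{-b}$ and $\log(b/a)=\beta$, we have $D\log P_k=\theta_k$. So (8) gives
$$D\ell_k=z-1+\theta_k,\qquad D\theta_k=-\theta_k(Dz+D\ell_k),\qquad D^2\ell_k=(1-\theta_k)Dz-\theta_kD\ell_k .$$
The first identity gives the formula for $DL$.

By (9), $D\ell_k\le\min(z,z^2/2)$. Therefore
$$D^2\ell_k\ge z(1-e^{-z})-\tfrac12z^2e^{-z}\ge\tfrac12z(1-e^{-z}).$$
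Integrate from $\beta=0$, using $z\le Dz\le2z$. This gives $D\ell_k\gtrsim\min(z,z^2)$, and then
$$D\ell_k\asymp D^2\ell_k\asymp\min(z,z^2)\asymp z(1-\theta_k).$$
Also $|D\theta_k|\le3ze^{-z}\lesssim1-\theta_k$, so $|D\log V|\lesssim1$. Differentiating the formula for $D^2\ell_k$ gives $|D^3\ell_k|\lesssim\min(z,z^2)$.

Summing over the parts proves all the estimates with $L+\log S$ in place of $L$. It remains to show, for large $\mathfrak g$, that
$$\sum_iD\ell_{\alpha_i}\ge\tfrac32\gamma,\qquad \sum_iD^2\ell_{\alpha_i}\ge\tfrac32D\gamma.$$
If $\gamma\le4$, this holds because $\mathfrak g$ is large. If $\gamma\ge4$, the identities above give $D\ell_k\ge\frac34z$ and $D^2\ell_k\ge\frac34Dz$, and we use $d\ge2$. ∎

**Lemma 5.** For $|s|\le\frac12$,
$$\mathcal A_k(s):=\int_0^1\sqrt{p_k(x)p_k(x+s)}\,dx\le\cosh(\beta s/2)^{-ck(1-\theta_k)}.$$

*Proof.* By symmetry take $s>0$. Note that $1-\mathcal A_k(s)=\frac12\|\sqrt{p_k}(\cdot+s)-\sqrt{p_k}\|_2^2$.

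*Case $k\beta^2\le1024$.* Here $p_k\asymp1$ and $1-\theta_k\asymp k\beta^2$. The first Fourier coefficient of $\Psi$ has modulus $\beta^2/(2\pi|\beta-2\pi i|)\asymp\beta^2$. Hence
$$1-\mathcal A_k(s)\gtrsim k^2\|\Psi(\cdot+s)-\Psi\|_2^2\gtrsim k^2\beta^4s^2,$$
which suffices.

*Case $k\beta^2>1024$.* Let $0\le x<x+\delta<1$. The arithmetic mean of $u(x)$ and $u(x+\delta)$ is $u(x+\delta')$, for some $\delta'\in[0,\delta]$ independent of $x$. Their geometric mean is smaller by the factor $\cosh(\beta\delta/2)$. By (7),
$$\sqrt{p_k(x)p_k(x+\delta)}=\cosh(\beta\delta/2)^{-k}\,p_k(x+\delta').$$
Using this with $\delta=s$ and $\delta=1-s$ gives $\mathcal A_k(s)\le2\cosh(\beta s/2)^{-k}$.

Put $s_0=8/(\beta\sqrt k)<\frac14$. For $s\ge s_0$ we have $\cosh(\beta s/2)^k\ge9$, so $\mathcal A_k(s)\le\cosh(\beta s/2)^{-k/2}\le\frac13$.

For $s<s_0$, put $j=\lceil s_0/s\rceil$, so that $js\in[s_0,\frac12]$. The triangle inequality in $L^2$ gives
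$$1-\mathcal A_k(s)\ge j^{-2}(1-\mathcal A_k(js))\gtrsim k\beta^2s^2,$$
which again suffices. ∎

## 5. Asymptotics of the generating function

**Proposition 6.** As $\mathfrak g\to\infty$, uniformly in $\alpha$ and $\beta$,
$$\mathbb P(w\in Q)\sim\sqrt{V/d}\;\prod_iP_{\alpha_i}.\tag{10}$$
Equivalently, by (3), (8) and Theorem B(i),
$$M(\beta)\sim\frac{\sqrt{2\pi d}\,(d/e)^d}{d!}\sqrt{\frac\kappa{2\pi}}\;e^{L(\beta)}.\tag{11}$$

*Proof.* It suffices to consider a sequence of pairs $(\alpha,\beta)$ with $\mathfrak g\to\infty$ in which either $\alpha$ is constant or $d\to\infty$. If $\alpha$ is constant, then $\beta\to\infty$ and both sides of (10) tend to $1$.

So let $d\to\infty$. Then
$$V\ge\kappa/(1+\beta)^2\to\infty.\tag{12}$$
Indeed, the middle term is $\asymp\mathfrak g$ for $\beta\le1$, and is $\asymp d$ for $\beta\ge1$ by (9).

**Step 1: change of measure.** Put
$$Y(s)=\sum_i\alpha_i\Psi(x_i+s),\qquad R=\frac{e^{\max Y}}{\int_0^1e^{Y(s)}ds}.$$
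Let $\tilde{\mathbb E}$ denote expectation when the $x_i$ are independent with densities $p_{\alpha_i}$. If $\Phi\ge0$ is invariant under simultaneous rotation of the $x_i$, then
$$\prod_if_{\alpha_i}\cdot\tilde{\mathbb E}\,\Phi=\mathbb E\big[\Phi\,e^{Y(0)}\big]=\mathbb E\Big[\Phi\int_0^1e^{Y}\Big].\tag{13}$$
Taking $\Phi=R$ and using Theorem B(ii) gives $M=e^L\,\tilde{\mathbb E}R$. By Stirling's formula, we must show that $\tilde{\mathbb E}R/\sqrt\kappa\to(2\pi)^{-1/2}$.

Since $\int p_k'=0$, we have $\int up_k=1$. Integration by parts gives
$$\int(k\Psi')^2p_k=k\big[\Psi'p_k\big]_{0^+}^{1^-}+k\beta^2\int up_k=k\beta^2(1-\theta_k).$$
Thus $Y'(0)$ has mean $0$ and variance $\kappa$ under the new law. Put
$$Z(t)=Y(t/\sqrt\kappa)-Y(0),\qquad |t|\le\sqrt\kappa/2.$$
Then $\tilde{\mathbb E}Z'(0)^2=1$ and $R/\sqrt\kappa=e^{\max Z}/\int e^{Z}$.

**Step 2: $Z$ is locally a parabola.** Fix $K\ge1$. Let $|t|\le K$, $s=t/\sqrt\kappa$ and $\eta=(1+\beta)|s|$. By (12), $\eta\to0$ uniformly in $t$. Write
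$$u(x+s)=e^{\beta s}u(x)-J_s(x).$$
For $x\in[0,1)$, we have $J_s(x)=\beta e^{\beta(x+s-1)}\mathbf 1[x\ge1-s]$ if $s>0$, and $J_s(x)=-\beta e^{\beta(x+s)}\mathbf 1[x<-s]$ if $s<0$. So $J_s$ has constant sign and is supported on an arc of length $|s|$ adjacent to $0$. It satisfies $|J_s|\lesssim\beta$ and $\int J_s=e^{\beta s}-1$.

On that arc, $0\le k(\Psi-\Psi(0))\le k\beta^2|s|\lesssim\eta z$. For small $\eta$, (9) therefore gives there
$$p_k\le e^{-z/2},\qquad0\le p_k-\theta_k\lesssim\eta ze^{-z/2}\lesssim\eta(1-\theta_k).$$

Now
$$Y'(s)-Y'(0)=\beta\sum_i\alpha_i\big(J_s(x_i)-(e^{\beta s}-1)u(x_i)\big).$$
Its mean is $-\beta(e^{\beta s}-1)V(1+O(\eta))=-\kappa s(1+O(\eta))$. By independence, its variance is
$$\lesssim\eta^2\kappa+\sum_i\alpha_i^2\beta^4|s|\,e^{-\alpha_i\gamma/2}\lesssim\eta^2\kappa+\eta\sum_i\alpha_i\beta^2(1-\theta_{\alpha_i})\lesssim\eta\kappa.$$
Hence $Z'(t)-Z'(0)+t\to0$ in $L^2$, uniformly for $|t|\le K$. Integrating,
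$$\sup_{|t|\le K}\big|Z(t)-Z'(0)t+t^2/2\big|\to0\quad\text{in probability.}\tag{14}$$

**Step 3: the rest of the circle is negligible.** Lemma 5 and $V\ge1$ give, for $|t|\ge1$,
$$\tilde{\mathbb E}e^{Z(t)/2}=\prod_i\mathcal A_{\alpha_i}(t/\sqrt\kappa)\le\cosh\Big(\frac t{2\sqrt V}\Big)^{-cV}\le e^{-c'|t|}.$$
Rotation invariance of the uniform law gives $\tilde{\mathbb E}e^{Z(t)}=1$ and $\tilde{\mathbb E}[Z'(t)^2e^{Z(t)}]=1$. Put
$$I_K=\int_{K\le|t|\le\sqrt\kappa/2}(1+|Z'|)\,e^{3Z/4}\,dt.$$
By Cauchy–Schwarz, $\tilde{\mathbb E}I_K\lesssim e^{-c'K/2}$.

The two intervals of integration eventually have length at least $1$, so $\sup_{|t|\ge K}e^{3Z/4}\le I_K$. On the event $I_K<1$, it follows that $Z<0=Z(0)$ outside $[-K,K]$ and that $\int_{|t|\ge K}e^Z\le I_K$.

For every real $v$, the maximum of $e^{vt-t^2/2}$ divided by its integral over $\mathbb R$ is $(2\pi)^{-1/2}$. Use (14) and the tightness of $Z'(0)$, then let $K\to\infty$. This shows that $R/\sqrt\kappa\to(2\pi)^{-1/2}$ in probability.

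**Step 4: uniform integrability.** Since $\max e^Y\le\int e^Y+\int|Y'|e^Y$, Cauchy–Schwarz gives
$$R^2\le2+2\,\frac{\int Y'^2e^Y}{\int e^Y}.$$
By (13) and rotation invariance, the last fraction has expectation $\tilde{\mathbb E}Y'(0)^2=\kappa$. So $R/\sqrt\kappa$ is bounded in $L^2$, and its mean converges to $(2\pi)^{-1/2}$. ∎

## 6. Proof of Theorem C

By Lemma 4, the equation $\rho=r+1$ is the same as $DL=2g$. We have $DL\to0$ as $\beta\to0$, and $DL\to\infty$ as $\beta\to\infty$. So a solution exists for $g\ge1$.

Every solution has $\mathfrak g\gtrsim g$. For large $g$, Lemma 4 gives $D^2L>0$ at every solution, so the solution is unique. At this solution put
$$v=D^2L=\beta\rho'(\beta)\asymp\mathfrak g\asymp g.$$
Since $|D\log\mathfrak g|\lesssim1$, we have $\mathfrak g\asymp g$ throughout $[\beta/2,2\beta]$. Thus Lemma 4 and (11) apply uniformly on that interval.

Consider any sequence of pairs $(g,\alpha)$ with $g\to\infty$. Let $X$ be the random variable with
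$$\mathbb P(X=2j)=M_j\beta^{2j}/M(\beta).$$
Fix a real $t$. By (11), the bound $|D\log\kappa|\lesssim1$ and Taylor's formula,
$$\mathbb E\,e^{t(X-2g)/\sqrt v}=e^{-2gt/\sqrt v}\,\frac{M(\beta e^{t/\sqrt v})}{M(\beta)}\longrightarrow e^{t^2/2}.$$
So $(X-2g)/\sqrt v$ converges in law to a standard Gaussian, and its characteristic function converges pointwise.

Since $X$ is even, Fourier inversion gives
$$\mathbb P(X=2g)=\frac1\pi\int_{-\pi/2}^{\pi/2}e^{-2ig\vartheta}\,\frac{M(\beta e^{i\vartheta})}{M(\beta)}\,d\vartheta .$$
By (4), the integrand has modulus at most $M(\beta\cos\vartheta)/M(\beta)$. For $|\vartheta|\le\pi/3$, this is $\lesssim e^{-cg\vartheta^2}$, by (11) and because $DL\gtrsim g$ on $[\beta/2,\beta]$. Since $M$ increases on $[0,\infty)$, the same bound with a smaller $c$ holds for all $|\vartheta|\le\pi/2$.

Substitute $\vartheta=t/\sqrt v$. Dominated convergence gives
$$\mathbb P(X=2g)\sim\sqrt{\frac2{\pi v}} .$$
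Finally,
$$c_g(\alpha)\,\frac{(\beta/d)^r}{r!}=\mathbb P(X=2g)\,C_\alpha(\beta/d).$$
Theorem B(i) and (10) now give the stated formula. The sequence was arbitrary, so the error is uniform. ∎

## 7. Proof of Theorem D

Put $\|\alpha\|=(\sum_i\alpha_i^2)^{1/2}\ge\sqrt d$. Let $\varphi$ be a periodic Lipschitz function with mean zero and $|\varphi'|\le\varepsilon$. Put $Y_\varphi(s)=\sum_i\alpha_i\varphi(x_i+s)$.

This function vanishes somewhere, so $\max|Y_\varphi|\le\int_0^1|Y_\varphi'|$. Jensen's inequality and Hoeffding's lemma give, for $\lambda\ge0$,
$$\mathbb E\exp\big(\lambda\max|Y_\varphi|/\|\alpha\|\big)\le2e^{\lambda^2\varepsilon^2/2}.\tag{15}$$

Fix $t>0$ and take $\beta^2=t/\|\alpha\|$, which tends to $0$. Apply (15) to $\omega$, and to $\beta^{-2}\Psi-\omega$, whose derivative is $O(\beta)$. It follows that $\max Y-tW_\alpha/\|\alpha\|\to0$ in probability, and that both terms have bounded exponential moments of every order. By Theorem B(ii),
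$$\sum_{j\ge0}\frac{M_j\,t^j}{\|\alpha\|^j}-\sum_{j\ge0}\frac{\mathbb E[W_\alpha^j]\,t^j}{j!\,\|\alpha\|^j}\longrightarrow0.$$

Both series have nonnegative coefficients and remain bounded for each $t>0$. They are therefore locally bounded on $\mathbb C$. Vitali's theorem gives
$$M_g-\mathbb E[W_\alpha^g]/g!=o(\|\alpha\|^g).$$
Moreover $W_\alpha\ge\max(0,Y_\omega(0))$. Comparing second and fourth moments gives $\mathbb EW_\alpha\ge\frac12\mathbb E|Y_\omega(0)|\gtrsim\|\alpha\|$. Hence $\mathbb E[W_\alpha^g]\ge(c\|\alpha\|)^g$, which proves the first assertion.

For $2g-2+m>0$, the ELSV formula [ELSV] states that
$$d^{\,m+2g-3}M_g=\int_{\overline{\mathcal M}_{g,m}}\frac{1-\lambda_1+\dots+(-1)^g\lambda_g}{\prod_i(1-\alpha_i\psi_i)} .$$
Replace $\alpha$ by $k\alpha$, divide by $k^{3g-3+m}$ and let $k\to\infty$. On the right, only the term without $\lambda$-classes survives. On the left, use the first assertion and $W_{k\alpha}=kW_\alpha$. This proves the second assertion. ∎

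## References

- [ALR] D. Accadia, D. Lewański, G. Ruzza, *On the large genus of Hurwitz numbers*, arXiv:2604.12880.
- [B] A. Buryak, *Double ramification cycles and the n-point function for the moduli space of curves*, Mosc. Math. J. 17 (2017).
- [BaL] S. Barazer, B. Louf, *High genus one part monotone Hurwitz numbers*, arXiv:2604.01190.
- [BDKS] B. Bychkov, P. Dunin-Barkowski, M. Kazarian, S. Shadrin, *Explicit closed algebraic formulas for Orlov–Scherbin n-point functions*, J. Éc. polytech. Math. 9 (2022).
- [BL] T. Budzinski, B. Louf, *Local limits of uniform triangulations in high genus*, Invent. Math. 223 (2021).
- [CLW] G. Chapuy, B. Louf, H. Walsh, *Random partitions under the Plancherel–Hurwitz measure, high genus Hurwitz numbers and maps*, Ann. Probab. 52 (2024); arXiv:2206.11315.
- [DPS] E. Duchi, D. Poulalhon, G. Schaeffer, *Bijections for simple and double Hurwitz numbers*, arXiv:1410.6521.
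- [DYZ] B. Dubrovin, D. Yang, D. Zagier, *Classical Hurwitz numbers and related combinatorics*, Mosc. Math. J. 17 (2017).
- [EFLW] A. Elvey Price, W. Fang, B. Louf, M. Wallner, *Bivariate asymptotics via random walks: application to large genus maps*, preprint.
- [ELSV] T. Ekedahl, S. Lando, M. Shapiro, A. Vainshtein, *Hurwitz numbers and intersections on moduli spaces of curves*, Invent. Math. 146 (2001).
- [GJ] I. Goulden, D. Jackson, *A proof of a conjecture for the number of ramified coverings of the sphere by the torus*, J. Combin. Theory Ser. A 88 (1999).
- [J] P. Johnson, *Double Hurwitz numbers via the infinite wedge*, Trans. Amer. Math. Soc. 367 (2015).
- [LT] B. Louf, L. Teyssier, *Very high genus double Hurwitz numbers via mixing times*, arXiv:2610.16818.
- [O] A. Okounkov, *Toda equations for Hurwitz numbers*, Math. Res. Lett. 7 (2000).
- [SSV] B. Shapiro, M. Shapiro, A. Vainshtein, *Ramified coverings of $S^2$ with one degenerate branching point and enumeration of edge-ordered graphs*, Adv. in Math. Sci. 34 (1997).
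- [V] R. Vakil, *Recursions, formulas, and graph-theoretic interpretations of ramified coverings of the sphere by surfaces of genus 0 and 1*, arXiv preprint, December 1998.
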